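\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Tt}{\tilde{T}}
\newcommand{\Gt}{\tilde{G}}
\newcommand{\Ubar}{\bar{U}}
\newcommand{\Vbar}{\bar{V}}
\newcommand{\Ybar}{\bar{Y}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title[Belyi maps with few bad primes]{Belyi maps with alternating
monodromy and few bad primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Roberts' conjecture on Belyi maps of large degree.  Namely, let
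$P$ be the set of primes dividing the order of a nonabelian finite simple
group, for example $\{2,3,5\}$.  Then there are Belyi maps over $\Q$ of
arbitrarily large degree $m$, with monodromy group $A_m$ and good reduction
outside $P$.  Even the number of them in a single degree is unbounded.  The
construction works for any hyperbolic curve in place of
$\PP^1-\{0,1,\infty\}$.  In particular, every smooth projective curve of
genus at least~$2$ in odd characteristic has unramified covers with
arbitrarily large alternating monodromy groups.  By specializing our Belyi
maps, we also prove the analogue of the Roberts--Venkatesh conjecture over
the cyclotomic $\Z_2$-extension of $\Q$.
\end{abstract}

\maketitle

A Belyi map is a finite map $X\to\PP^1$, from a smooth projective
geometrically connected curve, which is unramified away from $0$, $1$ and
$\infty$.  It is called full if its geometric monodromy group is $A_m$ or
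$S_m$, where $m$ is its degree.  If it is defined over $\Q$, then we say it
has good reduction at a prime $p$ if it extends to a finite map from a
smooth curve over $\Z_{(p)}$, still \'etale away from $0$, $1$ and
$\infty$.  Full Belyi maps over $\Q$ are easy to write down, but their bad
primes tend to grow with the degree.  For example, if $a$ and $b$ are
coprime positive integers then a suitable multiple of $z^a(1-z)^b$ is a
full Belyi map, whose bad primes are those dividing $ab(a+b)$.  Only
finitely many of these have all their bad primes in a given finite set.

Nevertheless, Roberts \cite[sec.~11]{Roberts} conjectured that there are
full Belyi maps over $\Q$ of arbitrarily large degree with good reduction
outside $P$, whenever $P$ contains the prime divisors of the order of a
nonabelian finite simple group.  He found many examples, with degrees
reaching the thousands when $P=\{2,3,5\}$, but we know of no finite $P$ for
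which the literature contains infinitely many.  We prove the conjecture, in
the strong form that the number of such maps of degree $m$ is an unbounded
function of $m$.

\begin{theorem}
\label{thm-belyi}
Let $T$ be a nonabelian finite simple group and $k\geq1$.  Then for
infinitely many $m$ there are $k$ Belyi maps of degree $m$, defined over
$\Q$ and having good reduction at all primes not dividing $|T|$, whose
disjoint union has geometric monodromy group $(A_m)^k$.  In particular, all
of them are full and no two are isomorphic over $\C$.
\end{theorem}

\begin{remark}
The proof depends on the classification of finite simple groups, through
the fact that a $6$-transitive finite permutation group is alternating or
symmetric.
\end{remark}

The theoretical evidence for the conjecture was a theorem of Roberts and
Venkatesh \cite{RV}.  Hurwitz spaces of $T$-covers of $\PP^1$ have good
reduction away from $|T|$, and they showed that when there are many branch
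points, the components of these spaces are full covers of the space of
branch loci.  Dunfield and Thurston \cite[Thm.~7.4]{DT} had proven a
similar result for unbranched covers of surfaces of large genus, following
work of Gilman \cite{Gilman} on free groups.  The difficulty is that these
theorems concern a whole braid group or mapping class group, while a Belyi
map sees only the image of $\pi_1(\PP^1-\{0,1,\infty\})$ in it.

We get around this by the method that Allcock and Hall \cite{AH} used for
the Hurwitz monodromy problem in degree~$4$.  It has three steps.  A normal
subgroup surjects to a simple monodromy group as soon as one of its
elements acts nontrivially.  A subgroup of a product of simple groups,
surjecting to each factor, is the whole product unless two factors are tied
together.  And a power of a twist can be used to tell factors apart.  Our
normal subgroup is the point-pushing subgroup, acting on the $T$-covers of
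a curve that are branched at a single moving point.  Such families go back
to Kodaira and Parshin, and the normality of this subgroup has been
exploited for linear representations in \cite{FL}, \cite{LV} and
\cite{CLT}.  We apply it to a Galois cover $Y$ of $\PP^1-\{0,1,\infty\}$ of
$2$-power degree and large genus.  The resulting full cover of $Y$ involves
no choices, so it descends to a cover of $\PP^1-\{0,1,\infty\}$ {\it of the
same degree}.  This is carried out in section~\ref{sec-1}.

\medskip
In section~\ref{sec-2} we give two more applications of the construction.
By a curve of type $(g,r)$ over a scheme $S$ we mean $U=\Ubar-D$, where
$\Ubar\to S$ is smooth and proper, with geometrically connected fibers of
dimension~$1$ and genus $g$, and $D$ is a closed subscheme that is finite
\'etale of degree $r$ over $S$.  It is hyperbolic if $2g-2+r>0$.  In
characteristic $p$, Grothendieck's theory \cite{SGA1} describes the covers
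of $U$ with monodromy group $A_m$ only when $m<p$.  Patching methods
provide many more covers of a generic curve \cite{Stevenson}, but do not
apply to a prescribed one.  Our covers exist for all curves at once.

\begin{theorem}
\label{thm-curves}
Let $U$ be a hyperbolic curve over a field $\kappa$ of characteristic
other than~$2$, and let $k\geq1$.  Then for infinitely many $m$ there are
$k$ finite \'etale covers of $U$ of degree $m$, defined over $\kappa$ and
tamely ramified along $D$, whose disjoint union has geometric monodromy
group $(A_m)^k$.
\end{theorem}

\noindent{\bf Question.\ }{\it Does theorem~\ref{thm-curves} hold in
characteristic~$2$, and does theorem~\ref{thm-belyi} have an analogue with
just two bad primes?\/}  Our method needs a simple group to start from, and
the theorems of Feit--Thompson and Burnside say that none is available.

\medskip
Roberts modeled his conjecture on one about number fields.  Call a field
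extension of degree $m$ full if its Galois closure has group $A_m$ or
$S_m$.  Roberts and Venkatesh \cite{RV} conjectured that $\Q$ has
infinitely many full extensions that are unramified at all primes not
dividing $|T|$.  Theorem~\ref{thm-curves} settles the corresponding
question for tame extensions of a global function field of odd
characteristic.  If the field has genus $g$, and ramification is allowed at
a set of places of total degree $r$, then there are tame full extensions of
unbounded degree if and only if $2g-2+r>0$.  (In the other cases the tame
fundamental group is solvable.)  For number fields, we can prove the
statement with $\Q$ replaced by its cyclotomic $\Z_2$-extension $K_\infty$,
the union of the fields $K_n=\Q\bigl(\cos(2\pi/2^n)\bigr)$.

\begin{theorem}
\label{thm-fields}
Let $P$ be the set of primes dividing the order of a nonabelian finite
simple group.  Then there are infinitely many $m$ with the following
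property.  For all large $n$, the field $K_n$ has a full extension of
degree $m$, which is unramified at all finite primes not above $P$ and
remains full of degree $m$ over $K_\infty$.  In particular, the Galois
group of the maximal extension of $\Q$ unramified outside $P\cup\{\infty\}$
has arbitrarily large alternating groups among its composition factors.
\end{theorem}

\begin{remarks}
This does not prove the conjecture of Roberts and Venkatesh, because how
large $n$ must be depends on $m$.  Also, the degrees $m$ in
theorem~\ref{thm-curves} can be taken to depend only on $g$, $r$, $k$ and
the characteristic.
\end{remarks}

\section{Proof of theorem~\ref{thm-belyi}}
\label{sec-1}

We begin with the group theory and topology, and turn to the algebraic
construction afterwards.  The first lemma is due to P.~Hall \cite{Hall}.
It is a form of \cite[lemma~7]{AH}, and we will apply it twice, first to
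$T$ and then to $A_m$.

\begin{lemma}
\label{lem-goursat}
Suppose $\f_1,\dots,\f_k$ are surjections from a group $F$ to a nonabelian
simple group $Q$, with distinct kernels.  Then
$(\f_1,\dots,\f_k):F\to Q^k$ is surjective.
\end{lemma}

\begin{proof}
By induction, $(\f_1,\dots,\f_{k-1})$ is surjective.  The image of its
kernel under $\f_k$ is normal in $Q$, and if this is all of $Q$ then we are
done.  Otherwise $\f_k$ factors through $Q^{k-1}$.  The only maximal normal
subgroups of $Q^{k-1}$ are the kernels of the projections, so $\f_k$ has
the same kernel as another $\f_i$, contrary to hypothesis.
\end{proof}

From now on $T$ is a fixed nonabelian finite simple group.  Its order is
even, by the Feit--Thompson theorem.  For any finite perfect group $G$ we
write $\Gt$ for its universal central extension.  This is perfect, its
order has the same prime divisors as $|G|$, and the kernel of $\Gt\to G$ is
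$H_2(G;\Z)$.  The next lemma is what will make our covers defined over
$\Q$.  When $T=A_5$, any element of order~$4$ in $\Tt={\rm SL}(2,5)$ will
do.

\begin{lemma}
\label{lem-x}
There exists $x\in\Tt$, whose image $c$ in $T$ has order~$2$, such that
every generator of $\langle x\rangle$ is conjugate to $x$.
\end{lemma}

\begin{proof}
By Glauberman's $Z^*$ theorem \cite{Glauberman}, every involution in a
nonabelian finite simple group commutes with one of its other conjugates.
So there are conjugate elements $s,t\in\Tt$ whose images in $T$ are
distinct commuting involutions.  Since $s^2$ is central, it equals $t^2$.
We take $x=st^{-1}$, whose image in $T$ has order~$2$.  Then
$s^{-1}xs=t^{-1}s=ts^{-1}=x^{-1}$.  So the central element $x^2$ is
conjugate to its inverse, which forces $x^4=1$.  Therefore $x^{\pm1}$ are
the only generators of $\langle x\rangle$.
\end{proof}

We fix such an $x$.  Suppose $C$ is a smooth projective connected curve
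over an algebraically closed field in which $|T|$ is invertible, and
$y\in C$.  Consider the surjections $\pi_1(C-\{y\})\to\Tt$ that carry some
inertia group at $y$ onto $\langle x\rangle$.  We define $\Omega(C,y)$ as
the set of kernels of the resulting surjections to $T$.  So its elements
are certain Galois covers of $C$, with deck group isomorphic to $T$, that
are branched only at $y$.

Over $\C$ this set has the following description.  Let $\Sigma_h$ be a
compact oriented surface of genus $h$ with one boundary circle, and with a
basepoint on the boundary.  Its fundamental group is free on the standard
generators $a_1,b_1,\dots,a_h,b_h$, and the boundary represents
$\partial=\prod a_ib_ia_i^{-1}b_i^{-1}$.  Cutting along simple closed
curves freely homotopic to the $a_i$ gives a disk with $2h$ holes, and the
standard loops around the holes are
\begin{equation}
\label{eq-holes}
a_1,\quad b_1a_1^{-1}b_1^{-1},\quad\dots,\quad
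a_h,\quad b_ha_h^{-1}b_h^{-1}.
\end{equation}
If $G$ is a finite perfect group and $\f:\pi_1(\Sigma_h)\to G$ is a
surjection, then $\f$ lifts to $\Gt$, and every lift is surjective.  The
image of $\partial$ is independent of the lift, and we call it
$\e(\f)\in\Gt$.  It is invariant under the mapping class group $\Gamma_h$
of $\Sigma_h$, whose elements are required to fix the boundary pointwise.
If $C$ has genus $h$, then lemma~\ref{lem-x} identifies $\Omega(C,y)$ with
$$
\Omega_h:=\bigl\{\ker\f\bigm|\f:\pi_1(\Sigma_h)\to T
\hbox{ is surjective and }\e(\f)=x\bigr\}.
$$

The next lemma is not new.  For closed surfaces it is due to Livingston
\cite{Livingston} and Dunfield--Thurston \cite[sec.~6]{DT}, and for
branched covers to Catanese, L\"onne and Perroni \cite{CLP}.  We need a
version in which one does not divide by $\Aut G$, so we give the proof,
following \cite{DT}.

\begin{lemma}
\label{lem-stable}
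Let $G$ be a finite perfect group.  If $h$ is large enough, then any two
surjections $\pi_1(\Sigma_h)\to G$ with the same invariant $\e$ are
equivalent under $\Gamma_h$.
\end{lemma}

\begin{proof}
The stabilization of a surjection $\pi_1(\Sigma_h)\to G$ means its
extension to $\pi_1(\Sigma_{h+1})$ that kills $a_{h+1}$ and $b_{h+1}$.
This operation is well-defined on equivalence classes.

First we explain how to recognize a stabilization.  Suppose
$\f:\pi_1(\Sigma_{h+1})\to G$ kills a nonseparating simple closed curve.
Surgery along it gives a copy of $\Sigma_h$, with a homomorphism $\f'$ to
$G$.  We claim that if $\f'$ is surjective, then $\f$ is equivalent to the
stabilization of $\f'$.  Indeed, $\Sigma_{h+1}$ is recovered by attaching a
tube to $\Sigma_h$, and we may move both feet of the tube near the
basepoint.  The monodromy around the tube is trivial, and the monodromy
along it is some element of $G$.  Dragging one foot around a loop $\lambda$
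leaves $\f'$ unchanged and multiplies this element by
$\f'(\lambda)^{\pm1}$.  So we can make it trivial, proving the claim.

Next we show that every surjection $\f$ is equivalent to a stabilization
when $h\geq n(n+1)$, where $n=|G|$.  Two of the elements
$\f(a_1\cdots a_j)$, $0\leq j\leq n$, coincide, so $\f$ kills
$a_{i+1}\cdots a_j$ for some $i<j\leq n$.  This is a product of some of the
loops \eqref{eq-holes}, taken in order, so it is represented by a simple
closed curve.  The curve is nonseparating because its homology class is not
zero.  After applying a mapping class supported on the first $n$ handles,
we may therefore suppose $\f(a_1)=1$.  Doing this for $n+1$ disjoint blocks
of $n$ handles gives $n+1$ indices $i$ with $\f(a_i)=1$.  Two of them have
the same $\f(b_i)$, so surgery along one of these two $a_i$ leaves a
surjection, and the claim applies.  Since there are only finitely many
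equivalence classes for each $h$, it follows that stabilization is
bijective on equivalence classes for all large $h$.

So it suffices to show that if $\e(\f)=\e(\psi)$, then $\f$ and $\psi$
become equivalent after repeated stabilization.  They agree on $\partial$,
so they define a $G$-cover of the double of $\Sigma_h$.  By Hopf's formula,
its class in $H_2(G;\Z)\subseteq\Gt$ is
$(\e(\f)\e(\psi)^{-1})^{\pm1}=1$.  Homology and oriented bordism agree in
dimension~$2$, so the cover extends over a compact connected oriented
$3$-manifold bounded by the double.  We regard this manifold as a cobordism
from $\Sigma_h$ to $\Sigma_h$ which is a product along the boundary circle.
It has a handle decomposition consisting of some $1$-handles followed by
equally many $2$-handles.  Both ends are got from the intermediate surface
by surgeries along curves that bound disks in the $3$-manifold.  By the
claim, the monodromy of the cover of the intermediate surface is equivalent
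to an iterated stabilization of $\f$, and also to one of $\psi$.
\end{proof}

\begin{lemma}
\label{lem-alternating}
The cardinality $m$ of $\Omega_h$ tends to infinity with $h$, and for all
large $h$ the image of $\Gamma_h$ in its symmetric group is $A_m$.
\end{lemma}

\begin{proof}
Since $\Tt$ is perfect, $x$ is a product of commutators.  Adding a handle
with $\f(a_i)=1$ and $\f(b_i)$ arbitrary does not change this product.  So
for some $h_0$ there is a surjection $\pi_1(\Sigma_{h_0})\to T$ with
invariant $x$, and adding further handles of this sort gives
$|\Omega_h|\geq|T|^{h-h_0}$.

Given six distinct elements of $\Omega_h$, we write them as the kernels of
surjections $\f_1,\dots,\f_6$ with invariant $x$.  By
lemma~\ref{lem-goursat}, these define a surjection to $T^6$.  The universal
central extension of $T^6$ is $\Tt^6$, and the invariant of this surjection
is $(x,\dots,x)$.  Lemma~\ref{lem-stable}, with $G=T^6$, now shows that
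$\Gamma_h$ is $6$-transitive on $\Omega_h$ for large $h$.  So its image is
$A_m$ or $S_m$; see \cite[sec.~5]{Cameron}.  The latter is impossible
because $\Gamma_h$ is perfect for $h\geq3$ \cite[sec.~5.1]{FM}.
\end{proof}

The Dehn twist in the boundary of $\Sigma_h$ acts on $\pi_1(\Sigma_h)$ by
an inner automorphism.  So the action on $\Omega_h=\Omega(C,y)$ factors
through the mapping class group $\Mod(C,y)$ of the closed surface with a
marked point.  Pushing $y$ around loops identifies $\pi_1(C,y)$ with a
normal subgroup of $\Mod(C,y)$, by the Birman exact sequence
\cite[sec.~4.2]{FM}.  The following is our counterpart of
\cite[lemma~6]{AH}.

\begin{lemma}
\label{lem-push}
For all large $h$, the point-pushing subgroup acts on $\Omega_h$ as $A_m$.
The pushes around nonseparating simple loops all act by permutations of the
same order $e$, and $e$ is even.
\end{lemma}

\begin{proof}
All nonseparating simple loops based at $y$ are equivalent under
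$\Mod(C,y)$, so their pushes are conjugate and it is enough to consider
one.  The push around a simple loop is the product of opposite Dehn twists
in the two boundary curves $\alpha$, $\alpha'$ of an annular neighborhood
of the loop \cite[sec.~4.2]{FM}.  We may take $\alpha$ to surround the
first hole in \eqref{eq-holes} and $\alpha'$ to surround all the others.
Then $\alpha$ represents $a_1$ and $\alpha'$ represents $a_1^{-1}\partial$.
The twist in $\alpha$ sends $b_1$ to $b_1a_1^{\pm1}$ and fixes the other
generators.

Choose a surjection to $T$ with invariant $x$ on the last $h-1$ handles.
We extend it to $\Sigma_h$ in two ways, by
$$
\f(a_1)=c,\ \f(b_1)=1
\qquad\hbox{and}\qquad
\psi(a_1)=c,\ \psi(b_1)=c.
$$
Both have invariant $x$, and their kernels are different because only one
contains $b_1$.  Both send $\partial$ to $c$, so they kill $\alpha'$ and
are fixed by the twist in $\alpha'$.  Since $c^2=1$, the twist in $\alpha$
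exchanges them.  Therefore the push has a $2$-cycle on $\Omega_h$, so $e$
is even.  In particular, the image of the point-pushing subgroup is a
nontrivial normal subgroup of $A_m$, hence all of it.
\end{proof}

Now we turn to algebraic geometry.  Suppose $S$ is a connected regular
noetherian scheme, whose generic point has characteristic~$0$, and on which
$|T|$ is invertible.  Let $f:V=\Vbar-D\to S$ be a curve of some type
$(g,r)$.  We will use three standard facts from \cite[exp.~XIII]{SGA1}.

\begin{enumerate}
\item[(a)] Every finite \'etale cover of $V$ is tamely ramified along $D$
in every fiber, and the normalization of $\Vbar$ in it is smooth and proper
over $S$.  (This is Abhyankar's lemma; see 2.3 and 5.5 there.)  Applying
this to the Galois closure shows that the monodromy group of the cover,
with its collection of inertia subgroups, is the same for all geometric
fibers of $f$, up to conjugacy.
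\item[(b)] If $G$ is a finite group whose order is invertible on $S$, then
$R^1f_*G$ is represented by a finite \'etale $S$-scheme, and its formation
commutes with base change (2.9).  Its fiber at a geometric point $s$ is the
set of conjugacy classes of homomorphisms $\pi_1(V_s)\to G$.  When $S$ is a
complex variety it agrees with the topologically defined local system, by
the Riemann existence theorem.
\item[(c)] If $f$ has a section $\sigma$, then $\pi_1(S,s)$ acts on the
maximal pro-$2$ quotient $\Pi$ of $\pi_1(V_s,\sigma(s))$, permuting its
inertia subgroups, and $\Pi\rtimes\pi_1(S,s)$ is a quotient of
$\pi_1(V,\sigma(s))$, with the second factor coming from $\sigma$ (4.3 and
4.4).
\end{enumerate}

Suppose $\cC\to S$ is a curve of type $(h,0)$ with a section $\tau$, and
take $V=\cC-\tau(S)$.  By (a) and (b), the surjections to $\Tt$ carrying
some inertia group onto $\langle x\rangle$ form a union of components of
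$R^1f_*\Tt$.  We write $\Omega(\cC,\tau)$ for the image of this union in
$(R^1f_*T)/\Aut T$.  It is a finite \'etale cover of $S$, with geometric
fibers $\Omega(\cC_s,\tau(s))$.

For the rest of the section, $A\subseteq\C$ is a field or Dedekind domain
containing $1/|T|$, and $U$ is a hyperbolic curve over $A$.  We fix
$u\in U(\C)$ and write $F$ for the topological fundamental group
$\pi_1(U(\C),u)$.  We call a connected Galois cover $Y\to U_\C$ of
$2$-power degree canonical if the corresponding open subgroup of the
pro-$2$ completion of $F$ is preserved by every automorphism that permutes
the inertia subgroups.  We write $\Ybar$ for the smooth compactification of
$Y$, and $y$ for a point of $Y$ above $u$.

\begin{lemma}
\label{lem-descent}
If $Y\to U_\C$ is canonical, then there is a finite \'etale cover $X\to U$,
defined over $A$, whose fiber over $u$ is $\Omega(\Ybar,y)$.  The action of
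$F$ on this fiber comes from a homomorphism $F\to\Mod(\Ybar,y)$, under
which each element of $\pi_1(Y,y)\subseteq F$ acts by pushing $y$ around
the corresponding loop in $\Ybar$.
\end{lemma}

\begin{proof}
We take $S=U$ and $V=U\times_AU$, with $f$ the first projection and
$\sigma$ the diagonal.  The fiber over the geometric point $u$ is $U_\C$,
so the group $\Pi$ in (c) is the pro-$2$ completion of $F$.  Since $Y$ is
canonical, the corresponding subgroup $\Pi_Y$ is preserved by $\pi_1(S,u)$.
The subgroup $\Pi_Y\rtimes\pi_1(S,u)$ defines a finite \'etale cover
$\cY\to V$, together with a lift $\tau$ of $\sigma$, whose fiber over $u$
is $(Y,y)$.  By (a), the normalization $\cC$ of $U\times_A\Ubar$ in $\cY$
is a smooth proper curve over $U$, with geometrically connected fibers, and
its fiber over $u$ is $\Ybar$.  We set $X=\Omega(\cC,\tau)$.  Then $F$ acts
on the fiber of $X$ via the monodromy $F\to\Mod(\Ybar,y)$ of the family of
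pointed surfaces $(\cC,\tau)$.

To compute this we work over $\C$ and write $R$ for $\pi_1(Y,y)$.  The
subgroup of $F\times F$ corresponding to $\cY$ contains the diagonal and
meets $1\times F$ in $1\times R$.  So it consists of the pairs of elements
that are congruent modulo $R$.  That is, $\cY_\C$ is the quotient of
$Y\times Y$ by the diagonal action of $F/R$, and $\tau$ is the image of the
diagonal.  The pullback of $(\cC,\tau)$ to $Y$ is therefore the constant
family $Y\times\Ybar\to Y$, with the diagonal section.  Its monodromy is
point-pushing, by definition.
\end{proof}

Since $\pi_1(Y,y)$ surjects to $\pi_1(\Ybar,y)$, lemma~\ref{lem-push} shows
that $X$ has monodromy group $A_m$ whenever $\Ybar$ has large genus.  It
remains to find many canonical covers of the same genus, and an element of
$F$ that distinguishes them.

\begin{lemma}
\label{lem-covers}
Let $k\geq1$.  For infinitely many $h$ there are canonical covers
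$Y_1,\dots,Y_k$ of $U_\C$, distinct positive integers $n_1,\dots,n_k$, and
an element $\gamma\in F$, such that each $\Ybar_i$ has genus $h$, and
$\gamma^{2^{n_i}}$ lifts to a simple loop in $Y_i$ which does not separate
$\Ybar_i$.
\end{lemma}

\begin{proof}
The mod~$2$ homology cover of $U_\C$ has degree at least~$4$, so its type
$(g',r')$ satisfies $2g'-2+r'\geq4$.  We take the mod~$2$ homology cover of
this curve in turn, and write $W_1$ for its compactification.  We claim
that the genus $g_1$ of $W_1$ is at least~$2$.  This is clear if $g'\geq2$.
Otherwise $r'\geq4$, so the second cover has ramification index~$2$ at
every puncture.  Then $2g_1-2$ is a positive multiple of
$2g'-2+r'/2\geq g'+1$, and the claim follows.

Let $W_2\to W_1$ be the mod~$2$ homology cover of the closed surface $W_1$.
Its genus is $g_2=g_1+d$ for some $d>0$.  We write $H$ for $H_1(W_2;\Z)$
and $L$ for the kernel of $H\to H_1(W_1;\Z)$.  The image of this map has
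finite index, so $H=L\oplus L'$ with $L$ of rank $2d$ and $L'$ of rank
$2g_1$.  For $n\geq kg_1$ and $i=1,\dots,k$, we define
$$
n_i=n+id
\qquad\hbox{and}\qquad
M_i=2^{n_i}H+2^{n-ig_1}L=2^{n-ig_1}L\oplus2^{n_i}L'.
$$
Since $2d(n-ig_1)+2g_1(n+id)=2g_2n$, every $M_i$ has index $2^{2g_2n}$ in
$H$.  So the corresponding unramified covers $\Ybar_i\to W_2$ all have the
same genus
$$
h=1+2^{2g_2n}(g_2-1).
$$
We take $Y_i$ to be the preimage of $U_\C$ in $\Ybar_i$.

To see that $Y_i$ is canonical, observe that every step of its construction
can be expressed in terms of $\Pi$ and its inertia subgroups.  Namely, the
$2$-adic homology of a cover is the abelianization of the corresponding
open subgroup, and that of its compactification is the quotient of this by
inertia.  The first expression for $M_i$ does not involve the choice of
$L'$.  So the subgroup corresponding to $Y_i$ is preserved by every
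automorphism permuting the inertia subgroups, and in particular it is
normal.

Finally, every primitive element of $H$ is represented by a simple closed
curve \cite[sec.~6.2]{FM}.  We choose one representing a basis vector of
$L'$, that avoids the punctures and passes through a point above $u$, and
we let $\gamma$ be its image in $F$.  Its homology class has order
$2^{n_i}$ in $H/M_i$.  So the lift of $\gamma^{2^{n_i}}$, starting above
the chosen point, goes exactly once around a component of the preimage of
this curve in $\Ybar_i$.  It is nonseparating because its image in $H$ is
not zero.
\end{proof}

\begin{lemma}
\label{lem-main}
Let $k\geq1$.  For infinitely many $m$ there are finite \'etale covers
$X_1,\dots,X_k$ of $U$ of degree $m$, whose disjoint union has monodromy
group $(A_m)^k$ over every geometric fiber of $U\to\Spec A$.
\end{lemma}

\begin{proof}
We take $Y_1,\dots,Y_k$ and $\gamma$ from lemma~\ref{lem-covers}, with $h$
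large enough for lemmas~\ref{lem-alternating} and~\ref{lem-push} to apply,
and with each $Y_i$ based at the start of the simple loop given there.  Let
$X_1,\dots,X_k$ be the covers provided by lemma~\ref{lem-descent}.  They
all have degree $m=|\Omega_h|$, which can be made arbitrarily large.  Write
$\rho_i$ for the action of $F$ on the fiber of $X_i$.  Its image lies in
$A_m$ by lemma~\ref{lem-alternating}, and already
$\pi_1(Y_i)\subseteq F$ surjects to $A_m$ by lemma~\ref{lem-push}.

The same lemma shows that $\rho_i(\gamma)^{2^{n_i}}$ has order $e$, which
is even and independent of $i$.  If the square of a group element has even
order, then the element itself has exactly twice that order.  Therefore
$\rho_i(\gamma)$ has order $2^{n_i}e$.  These orders are distinct, so the
$\rho_i$ have distinct kernels, and $F$ surjects to $(A_m)^k$ by
lemma~\ref{lem-goursat}.  This proves the assertion for the geometric fiber
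$U_\C$, and (a) gives it for all the others.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-belyi}:]
We apply lemma~\ref{lem-main} with $A=\Z[1/|T|]$ and
$U=\PP^1_A-\{0,1,\infty\}$.  By (a), the normalization of $\PP^1_A$ in
$X_i$ is smooth and proper over $A$.  Its generic fiber is geometrically
connected because $A_m$ is transitive.  So it is a Belyi map over $\Q$,
with good reduction at every prime not dividing $|T|$, and the lemma gives
the monodromy group.
\end{proof}

\section{Proof of theorems~\ref{thm-curves} and \ref{thm-fields}}
\label{sec-2}

Both theorems follow from lemma~\ref{lem-main} by specialization.  For the
first we reduce the covers modulo a prime, and for the second we restrict
them to a point of the base curve.

\begin{proof}[Proof of theorem~\ref{thm-curves}:]
Since $U$ is defined over a finitely generated subfield of $\kappa$, and
the geometric monodromy group of a cover is unchanged by extending the
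ground field, we may suppose $\kappa$ is finitely generated.  If it has
characteristic~$0$ then it embeds in $\C$, and we apply
lemma~\ref{lem-main} with $A=\kappa$ and $T=A_5$.

Now suppose $\kappa$ has characteristic $p>2$.  There is a nonabelian
simple group $T$ of order prime to $p$.  For $p=3$ we use the Suzuki group
${\rm Sz}(8)$, of order $2^6\cdot5\cdot7\cdot13$, for $p=5$ we use
${\rm PSL}(2,7)$, and for $p>5$ we use $A_5$.  Let $A$ be a Cohen ring of
$\kappa$, so $A$ is a complete discrete valuation ring of
characteristic~$0$ with residue field $\kappa$.  It contains $1/|T|$, and
it embeds in $\C$ because it has the cardinality of the continuum.  The
curve $\Ubar$ lifts to a smooth proper curve over $A$
\cite[exp.~III, 7.4]{SGA1}.  Also, $D$ lifts to a finite \'etale
$A$-scheme, and its embedding in $\Ubar$ lifts by smoothness and Hensel's
lemma.  So $U$ is the closed fiber of a hyperbolic curve over $A$.  We
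apply lemma~\ref{lem-main} to this curve and restrict the covers to $U$.
They are tamely ramified by (a).
\end{proof}

For theorem~\ref{thm-fields} we cannot use the ordinary Hilbert
irreducibility theorem, since $\PP^1-\{0,1,\infty\}$ has only finitely many
points over $\Z[1/|T|]$.  But roots of unity provide infinitely many
integral points over $K_\infty$, and there is a substitute that applies to
them, due to Dvornicich and Zannier \cite[Cor.~1]{DZ}; see also
\cite[Thm.~2.1]{Zannier}.  Write $\Q^c$ for the field generated by all
roots of unity.  Their result implies that if $q\in\Q[z,w]$ has positive
degree in $w$, and $q(z^l,w)$ is absolutely irreducible for every $l\geq1$,
then $q(\zeta,w)$ is irreducible over $\Q^c$ for all but finitely many
roots of unity $\zeta$.

\begin{proof}[Proof of theorem~\ref{thm-fields}:]
Let $T$ be the simple group, and let $X\to U=\PP^1-\{0,1,\infty\}$ be one
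of the covers over $\Z[1/|T|]$ given by lemma~\ref{lem-main}, of degree
$m\geq5$.  Define $\theta(z)=(z+2+z^{-1})/4$, so that
$$
\theta(z)=\frac{(1+z)^2}{4z}
\qquad\hbox{and}\qquad
\theta(z)-1=\frac{(1-z)^2}{4z}.
$$
If $\zeta$ has order $2^n\geq4$, then $1\pm\zeta$ are units away from~$2$.
So $\theta(\zeta)$ is a point of $U$ over $\mathcal{O}_{K_n}[1/|T|]$.  The
fiber of $X$ over it gives an \'etale $K_n$-algebra $E_n$ of degree $m$,
unramified at all finite primes not above $P$.

Let $Z\to U_\Q$ be the cover whose fibers are the sets of ordered
$(m-2)$-tuples of distinct points in the fibers of $X$.  The group $A_m$ is
transitive on these tuples.  For every $l\geq1$, the map
$z\mapsto\theta(z^l)$ is Galois over $\C$, with dihedral deck group of
order $2l$.  So the geometric monodromy group of the pullback of $X$ by
this map is a normal subgroup of $A_m$ with solvable quotient, which must
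be $A_m$ itself.  Therefore the pullback of $Z$ is geometrically
irreducible.

Choose $q\in\Q[z,w]$, monic in $w$, that defines the function field of
$\theta^*Z$ over $\Q(z)$.  We have just shown that $q(z^l,w)$ is absolutely
irreducible for all $l$.  Also, $q(\zeta,w)$ defines the fiber of
$\theta^*Z$ over $\zeta$, with finitely many exceptions.  So for all large
$n$, the theorem of Dvornicich and Zannier shows that the absolute Galois
group of $\Q^c$ is transitive on the fiber of $Z$ over $\theta(\zeta)$.
That is, it acts $(m-2)$-transitively on the fiber of $X$, so its image
contains $A_m$.  Since $K_n\subseteq K_\infty\subseteq\Q^c$, it follows
that $E_n$ is a full field extension of $K_n$ and remains so over
$K_\infty$.

For the last assertion, note that $K_n$ is Galois over $\Q$ and unramified
away from $2\in P$.  So the Galois closure of $E_n$ over $\Q$ is unramified
outside $P\cup\{\infty\}$, and its Galois group has a normal subgroup that
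surjects to $A_m$ or $S_m$.
\end{proof}

\begin{remark}
The mechanism behind lemma~\ref{lem-descent} can also be seen in the
genus~$0$ setting of \cite{Roberts} and \cite{RV}.  For $N$ a power of~$2$,
the roots of $(z^N-t)(z-1)$ are distinct whenever $t\neq0,1,\infty$, in
every characteristic but~$2$.  After setting $t=s^N$ and dividing $z$ by
$s$, they become the $N$th roots of unity, which stand still, together with
the single moving point $1/s$.  So the monodromy of this family of branch
loci contains a point-pushing subgroup.  We worked in large genus instead,
because that gives many covers of the same degree and applies to every
hyperbolic curve.
\end{remark}

\end{document}
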